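\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\bt}{\mathbf t}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

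\title[Optimal shrinking speed]{The optimal shrinking speed for expanding translates of nondegenerate submanifolds and non-improvability of Dirichlet's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $a(t)=\diag(t^n,t^{-1},\ldots,t^{-1})$ act on the space of unimodular lattices in $\R^{n+1}$. Consider a submanifold of an expanding horospherical leaf that is nondegenerate in the sense of Kleinbock and Margulis, with no further smoothness. For nondecreasing $R$, we prove that the $a(t)$-translates of the shrinking balls of radius $R(t)t^{-(n+1)}$ around almost every point of the submanifold equidistribute if and only if $\int^\infty dt/(tR(t))<\infty$. Shah and Yang obtained the radius $t^{-1}$ under a stronger hypothesis on the submanifold. We also give a necessary and sufficient condition for equidistribution around each individual point. As consequences, almost every point of a nondegenerate submanifold is Birkhoff generic and admits no improvement of Dirichlet's theorem, with or without weights.
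\end{abstract}

\maketitle

\section{Introduction}

For $z\in\R^n$, $(N_1,\ldots,N_n)\in\N^n$ and $0<\lambda\le1$, consider the following two systems in integer unknowns:
\begin{gather}
\abs{q_1z_1+\cdots+q_nz_n-p}\le \lambda/(N_1\cdots N_n),\quad \abs{q_i}\le\lambda N_i,\quad (q_1,\ldots,q_n)\ne0;\label{eq:DA}\\
\abs{qz_i-p_i}\le\lambda/N_i,\quad 0<\abs q\le\lambda N_1\cdots N_n.\label{eq:DB}
\end{gather}
By the theorems of Dirichlet and Minkowski, both are solvable when $\lambda=1$. For equal $N_i$, Davenport and Schmidt \cite{DS} showed that for almost every $z$ no $\lambda<1$ will do, and they began the study of this question on curves. Kleinbock and Weiss \cite{KW} considered all nondegenerate submanifolds and all sequences with $\min_iN_i\to\infty$, and ruled out sufficiently small $\lambda$.

The full range $\lambda<1$ has been reached under additional hypotheses. Shah \cite{Shah09,Shah10} treated analytic curves. For equal $N_i$, Shi and Weiss \cite{ShiWeiss} treated $C^2$ curves in the plane, and Shah and Yang \cite{SY} treated $(n+1)$-times differentiable submanifolds that are nonplanar in the sense of Pyartli. For general $N_i$, Shah and Yang \cite{SY2} treated $C^{2n}$ curves. Here we obtain the full range for all nondegenerate submanifolds.

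\begin{definition}[Nondegenerate submanifold, after \cite{KM}]
Let $\Omega\subset\R^d$ be open. An immersion $\psi:\Omega\to\R^n$ is \emph{nondegenerate} if, for some $l\ge2$, it is of class $C^l$ and its partial derivatives of orders $1,\ldots,l$ span $\R^n$ at every point.
\end{definition}

Throughout the article $\psi$ is such a map. (The value $l=1$ would only describe open subsets of $\R^n$, for which one can take $\psi$ to be the identity.)

\begin{theorem}\label{thm:Dirichlet}
Let $\mathcal N$ be a sequence in $\N^n$ along which $\min_iN_i\to\infty$. For almost every $s\in\Omega$ and every $\lambda<1$, there are infinitely many terms of $\mathcal N$ for which neither \eqref{eq:DA} nor \eqref{eq:DB} is solvable with $z=\psi(s)$.
\end{theorem}

\subsubsection*{Comparing the hypotheses}
For $n\ge2$, the submanifolds of \cite{SY} are nondegenerate with $l=n$. The present class also contains every $C^n$ curve whose first $n$ derivatives are independent. In every dimension it contains the $C^2$ hypersurfaces whose second fundamental form is nowhere zero.

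\subsubsection*{Notation}
Let $G=\SL(n+1,\R)$, let $\cL=G/\SL(n+1,\Z)$ be the space of unimodular lattices, and let $\mu$ be its invariant probability measure. Lebesgue measure is written $\abs{\,\cdot\,}$. For $z\in\R^n$, $\bt\in(0,\infty)^n$ and $t>0$, put
\[
u(z)=\begin{pmatrix}1&z\\0&I_n\end{pmatrix},\quad a(\bt)=\diag(t_1\cdots t_n,t_1^{-1},\ldots,t_n^{-1}),\quad a(t)=a(t,\ldots,t).
\]
Since $a(t)$ stretches $u(\R^n)$ by the factor $t^{n+1}$, translates of balls of radius $O(t^{-(n+1)})$ cannot equidistribute. The main theorem says exactly how much larger the radius must be.

\begin{theorem}\label{thm:main}
Let $x\in\cL$. Let $R:[1,\infty)\to[1,\infty)$ be nondecreasing, and suppose that $r(t):=R(t)t^{-(n+1)}\to0$.
\begin{enumerate}
\item If $\int_1^\infty\frac{dt}{tR(t)}<\infty$, then almost every $s\in\Omega$ has the following property. For every bounded Borel set $C\subset\R^d$ of positive measure and every $f\in C_c(\cL)$,
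\begin{equation}\label{eq:local}
\lim_{t\to\infty}\frac1{\abs C}\int_Cf\bigl(a(t)u(\psi(s+r(t)\eta))x\bigr)\,d\eta=\int f\,d\mu.
\end{equation}
\item If $\int_1^\infty\frac{dt}{tR(t)}=\infty$, then for almost every $s\in\Omega$ there is a sequence $t_i\to\infty$ along which the averages in \eqref{eq:local} tend to $0$ for all $C$ and $f$.
\end{enumerate}
\end{theorem}

Thus the radius $t^{-(n+1)}(\log t)^{1+\epsilon}$ is large enough, and $t^{-(n+1)}\log t$ is not.

The next theorem describes what happens at each point. For $x\in\cL$, let $\cW(x)$ be the set of nonzero elements, decomposable or not, of the lattices $\bigwedge^kx$, $1\le k\le n$. For $a\in G$ and a ball $B\subset\Omega$, put
\[
\tau(a,x,B)=\inf_{w\in\cW(x)}\ \sup_{s\in B}\norm{au(\psi(s))w}.
\]

\begin{theorem}\label{thm:criterion}
Let $t_i>0$ and $x_i\in\cL$, and let $B_i$ be balls whose radii tend to $0$ and whose centers converge in $\Omega$. The images of normalized Lebesgue measure on $B_i$ under $s\mapsto a(t_i)u(\psi(s))x_i$ converge to $\mu$ if and only if $\tau(a(t_i),x_i,B_i)\to\infty$.

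Moreover, for $x\in\cL$ and $r(t)=t^{-1}$, the limit \eqref{eq:local} holds for all $s$ outside a countable union of $C^1$ submanifolds of dimension $d-1$.
\end{theorem}

\begin{theorem}\label{thm:weights}
Let $x\in\cL$.
\begin{enumerate}
\item For every absolutely continuous probability measure $\nu$ on $\Omega$ and $f\in C_c(\cL)$,
\[
\int f\bigl(a(\bt)u(\psi(s))x\bigr)\,d\nu(s)\to\int f\,d\mu\quad\text{as }\min_it_i\to\infty.
\]
\item Let $a_t=a(e^{b_1t},\ldots,e^{b_nt})$, where all $b_i>0$. For almost every $s\in\Omega$ and all $f\in C_c(\cL)$, we have $\frac1S\int_0^Sf(a_tu(\psi(s))x)\,dt\to\int f\,d\mu$ as $S\to\infty$.
\end{enumerate}
\end{theorem}

\subsubsection*{Deduction of Theorem~\ref{thm:Dirichlet} from Theorem~\ref{thm:weights}}
We use Dani's correspondence as in \cite{KW,Shah09}. Let $O_\lambda$ be the set of $y\in\cL$ such that neither $y$ nor its dual $y^*$ has a nonzero vector of supremum norm at most $\lambda$. For $\lambda<1$ it is open and contains $\Z^{n+1}$. If $a(N_1,\ldots,N_n)u(z)\Z^{n+1}\in O_\lambda$, then neither system is solvable. The set of $s$ for which these lattices, with $z=\psi(s)$, avoid $O_\lambda$ from a given term of $\mathcal N$ onwards is null. Otherwise normalized Lebesgue measure on it would contradict Theorem~\ref{thm:weights}(1). Now let $\lambda\to1$ along a sequence.

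\subsubsection*{Earlier results and shrinking speed}
The closest earlier work is \cite{SY}, which proves the last assertion of Theorem~\ref{thm:criterion} for its class of submanifolds and raises the possibility that the speed $t^{-1}$ is not optimal. The weighted theorem \cite{SY2} has the same speed. Solan and Wieser \cite{SW} proved Birkhoff genericity for analytic curves and equal weights, and asked for an extension to smooth curves. Theorem~\ref{thm:weights}(2) gives one for curves in $\R^n$. Their proof contains a bound for ``long intervals'' which, in the notation of Proposition~\ref{prop:manifold}, has the shape $R^{-\delta}$ for some $\delta>0$. Theorem~\ref{thm:main} needs the exact order $R^{-1}$.

For $x=\Z^{n+1}$, the obstruction to equidistribution that comes from $\bigwedge^nx$ is a rational point close to $\psi(s)$. It is governed by Khintchine's theorem on manifolds, whose convergence case is due to Beresnevich and L.~Yang \cite{BY} and whose divergence case was completed by Beresnevich and Datta \cite{BD}. For this $x$, Theorem~\ref{thm:main}(2) is in essence that divergence case, and we include a short proof valid for all $x$. The main point is part (1), where all the exterior powers must be controlled.

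Some earlier results go further in other directions. The articles \cite{SY,SY2} allow $G$ to act on any finite volume homogeneous space, and \cite{Shah10,SY2} allow some $t_i$ to stay bounded. We treat neither extension, and our proofs use the special role of the exterior powers for $\cL$. For $n=2$, equidistribution with a polynomial rate is known \cite{Yang,DJ}. We obtain no rate.

\subsubsection*{Organization of the article}
In \S\ref{sec:basic} we prove a sharp bound for the time that a unipotent segment spends near lattices with an almost invariant multivector. In \S\ref{sec:segments} we show that such multivectors are the only obstruction to equidistribution of these segments. In \S\ref{sec:manifold} we transfer both facts to nondegenerate submanifolds. The equidistribution theorems are proved in \S\ref{sec:equi}, and Theorem~\ref{thm:main}(2) in \S\ref{sec:escape}.

\section{Basic estimate}\label{sec:basic}

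\subsubsection*{Notation and standard facts}
Let $e_0,\ldots,e_n$ be the standard basis of $\R^{n+1}$, and identify $\R^n$ with the span of $e_1,\ldots,e_n$. Give $V=\bigoplus_{k=1}^n\bigwedge^k\R^{n+1}$ the Euclidean norm for which the usual basis $(e_J)$ is orthonormal. For $w\in V$,
\[
u(z)w=w+X_zw,\qquad X_zw=e_0\wedge\iota_zw,
\]
where $\iota_z$ is contraction with $z$. We have $X_zX_{z'}=0$ and $\norm{X_z}\le\abs z$. Define
\[
m(y,z)=\min_{w\in\cW(y)}\max(\norm w,\norm{X_zw})\qquad(y\in\cL,\ z\in\R^n).
\]
The group $\mathrm O(n)$ acts on $\cL$ and on $\R^n$, and preserves $\mu$ and $m$.

Let $\lambda_1(y)$ be the length of a shortest nonzero vector of $y$. By reduction theory there is $\sigma=\sigma(n)$ with the following property.
\begin{itemize}
\item[(R)] Let $\eps\le1\le M$ and $\lambda_1(y)\ge\eps$. In the basis of $V$ induced by a reduced basis of $y$, the $w\in\cW(y)$ with $\norm w\le M$ have integer coordinates $\ll(M/\eps)^\sigma$. The number of such $w$ is $\ll(M/\eps)^\sigma$.
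\end{itemize}

A function $F$ is \emph{$(C_0,\alpha)$-good} on a set if $\abs{\{s\in B:\abs{F(s)}<\eps\sup_B\abs F\}}\le C_0\eps^\alpha\abs B$ for all balls $B$ in that set and all $\eps>0$. The norm of an affine map on $\R$ is good with $\alpha=1$. For a primitive subgroup $\Delta$ of a lattice, $w_\Delta$ denotes the exterior product of a basis of $\Delta$.

\begin{theorem}[Kleinbock and Margulis {\cite[Theorem~5.2]{KM}}]\label{thm:KM}
Let $B\subset\R^d$ be a ball, $h:3^{n+1}B\to G$ continuous, $x\in\cL$ and $0<\rho\le1$. Suppose that for every primitive $\Delta\subset x$ the function $\norm{h(\cdot)w_\Delta}$ is $(C_0,\alpha)$-good on $3^{n+1}B$ and has supremum at least $\rho$ on $B$. Then for all $\eps>0$,
\[
\abs{\{s\in B:\lambda_1(h(s)x)<\eps\}}\ll_{n,d,C_0,\alpha}(\eps/\rho)^\alpha\abs B.
\]
\end{theorem}

The integral test in Theorem~\ref{thm:main} comes from the following estimate.

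\begin{proposition}[Basic estimate]\label{prop:basic}
Let $M\ge1$ and $0<\delta\le1/2$. Let $y\in\cL$, $\abs z=1$ and $L\ge1$ satisfy $m(y,Lz)\ge L^\delta$. Then for $1\le R\le L^{\delta/2}$,
\[
\abs{\{\eta\in[0,L]:m(u(\eta z)y,Rz)\le M\}}\ll_{n,M,\delta}L/R.
\]
\end{proposition}

After a rotation we may take $z=e_1$. Put $u_\eta=u(\eta e_1)$ and $h_\lambda=\diag(\lambda,\lambda^{-1},1,\ldots,1)$. Write $w=e_0\wedge w_++e_1\wedge w_-+w_0$, where $w_\pm$ involve only $e_2,\ldots,e_n$, and each term of $w_0$ contains both or neither of $e_0,e_1$. In the coordinates $(w_+,w_-,w_0)$,
\[
u_\eta w=(w_++\eta w_-,w_-,w_0),\quad h_\lambda w=(\lambda w_+,\lambda^{-1}w_-,w_0),\quad\norm{X_{e_1}w}=\abs{w_-}.
\]
Let $\cW_M=\{w\in\cW(y):\abs{w_0}\le M\}$. For a compact interval $I$, put
\[
p_I(w)=\max_{\eta\in I}\abs{w_++\eta w_-},\quad\Theta_w(I)=\frac{\abs I^{1/2}}{p_I(w)},\quad\Theta(I)=\max\Bigl(1,\sup_{w\in\cW_M}\Theta_w(I)\Bigr).
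\]
Since $\abs I\abs{w_-}\le2p_I(w)$ for every $I$, we have
\begin{equation}\label{eq:p}
p_I(w)\le2\frac{\abs I}{\abs{I'}}\,p_{I'}(w)\qquad\text{for }I'\subset I.
\end{equation}
In Lemmas~\ref{lem:height} and~\ref{lem:count} the lattice $y$ is arbitrary and the constants do not depend on it. In proving them we may assume that $\Theta(I)<\infty$.

\subsection*{A height inequality}
The proof of the next lemma uses a height function of the type introduced in \cite{EMM,BQ}, together with a sum over nearby vectors as in \cite{EMiMo}.

\begin{lemma}\label{lem:height}
Let $1<\theta<2$ and $\epsilon>0$. If $I$ is divided into $N$ equal intervals $I'$, where $N$ is a power of $2$, then
\[
\sum_{I'}\Theta(I')^\theta\ll_{n,M,\theta,\epsilon}N^{\theta/2+\epsilon}\Theta(I)^\theta+N.
\]
\end{lemma}

\begin{proof}
We may assume that $\theta/2+\epsilon<1$. Affine maps are good with exponent $1$, so the $i$-th smallest of the numbers $p_{I'}(w)$ is $\gg(i/N)p_I(w)$. Together with \eqref{eq:p} this gives
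\begin{equation}\label{eq:one}
\Theta_w(I')\le2N^{1/2}\Theta_w(I),\qquad\sum_{I'}\Theta_w(I')^\theta\le C_1N^{\theta/2}\Theta_w(I)^\theta,
\end{equation}
where $C_1=C_1(n,\theta)$.

Let $\eps\in(0,1)$ be small in terms of $n$ and $N$, and put $\eps_j=\eps^{j(n+1-j)}$. Call a primitive $\Delta\subset y$ of rank $j\in[1,n]$ \emph{admissible} if $\abs{(w_\Delta)_0}\le\eps_j$. Let $\phi(I)$ be the maximum of $1$ and the numbers $\eps_j\Theta_{w_\Delta}(I)$ for admissible $\Delta$. Thus $\phi\le\Theta$. Put $\lambda=2\phi(I)$, $g_\eta=h_{\lambda\abs I^{-1/2}}u_\eta$ and $\norm w_*=\max_{\eta\in I}\norm{g_\eta w}$. Then
\begin{equation}\label{eq:star}
\max\bigl(\lambda/\Theta_w(I),\abs{w_0}\bigr)\le\norm w_*\le3\max\bigl(\lambda/\Theta_w(I),\abs{w_0}\bigr).
\end{equation}
Hence $\norm{w_\Delta}_*\ge\eps_j$ for every primitive $\Delta$ of rank $j$. This includes $j=0$ and $j=n+1$, where both sides are $1$.

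Call an admissible $\Delta$ \emph{dominant} if $\eps_j\Theta_{w_\Delta}(I)\ge\phi(I)/N$. Then $\norm{w_\Delta}_*\le6N\eps_j$. Suppose that $\Delta\ne\Delta'$ are dominant of rank $j$. Their intersection $\Delta_1$ and the saturation $\Delta_2$ of their sum have ranks $j-i$ and $j+i$ for some $i\ge1$. By \cite[Lemma~5.6]{EMM},
\[
\norm{g_\eta w_{\Delta_1}}\norm{g_\eta w_{\Delta_2}}\le\norm{g_\eta w_\Delta}\norm{g_\eta w_{\Delta'}}.
\]
By goodness, there is $\eta\in I$ at which both factors on the left are comparable to their maxima. So $\eps^{-2i^2}\eps_j^2=\eps_{j-i}\eps_{j+i}\ll_nN^2\eps_j^2$, which is false for small $\eps$. Therefore there are at most $n$ dominant subgroups. Apply the second inequality of \eqref{eq:one} to them, and the first to the other admissible subgroups. Since $1-\theta/2\le\theta/2$, we get
\begin{equation}\label{eq:phi}
\sum_{I'}\phi(I')^\theta\le N+(4+nC_1)N^{\theta/2}\phi(I)^\theta.
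\end{equation}

Let $S(I)$ be the sum of $\Theta_w(I)^\theta$ over the $w\in\cW_M$ with $\Theta_w(I)\ge\phi(I)$. These $w$ have $\norm w_*\le6M$ by \eqref{eq:star}. By Theorem~\ref{thm:KM}, $\lambda_1(g_\eta y)\gg_{n,\eps}1$ for some $\eta\in I$. So by (R) the sum has at most $m_0=m_0(n,N,M)$ terms, for every interval $I$. We separate the terms of $S(I')$ according to whether $w$ occurs in $S(I)$. Then \eqref{eq:one} gives
\[
\sum_{I'}S(I')\le C_1N^{\theta/2}S(I)+4Nm_0\,N^{\theta/2}\phi(I)^\theta.
\]
By \eqref{eq:phi}, the function $\Psi=\phi^\theta+S/(4Nm_0)$ therefore satisfies
\[
\sum_{I'}\Psi(I')\le(5+nC_1)N^{\theta/2}\Psi(I)+N.
\]

Now define $\Psi$ with a fixed $N=N_0$, a power of $2$ such that $N_0^\epsilon\ge5+nC_1$. We have $\Psi\asymp\Theta^\theta$, because $\Theta^\theta\le\phi^\theta+S\le(1+m_0)\Theta^\theta$. Iteration proves the lemma when $N$ is a power of $N_0$. The remaining cases follow from the first inequality of \eqref{eq:one}.
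\end{proof}

\subsection*{Counting excursions of a given length}
Lemma~\ref{lem:height} alone would give the basic estimate with $R^{-1+\epsilon}$ in place of $R^{-1}$. The next lemma allows us to confine this loss to a number of scales that does not depend on $R$.

\begin{lemma}\label{lem:windows}
Let $q$ be a seminorm on $\R^k$, and let $S$ be a set of nonzero integer vectors of length at most $H$. There are at most $k$ numbers $q_j\ge0$ such that every $v\in S$ satisfies $q_j\le q(v)\le kH^kq_j$ for some $j$.
\end{lemma}

\begin{proof}
Choose $v_j\in S$ successively, minimizing $q$ outside the span of $v_1,\ldots,v_{j-1}$, and put $q_j=q(v_j)$. Given $v\in S$, let $j$ be least such that $v$ lies in the span of $v_1,\ldots,v_j$. Then $q(v)\ge q_j\ge\cdots\ge q_1$. By Cramer's rule and Hadamard's inequality, the coefficients of $v$ in terms of $v_1,\ldots,v_j$ are at most $H^k$ in absolute value.
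\end{proof}

The next lemma bounds a count by a power of a height, in the manner of Eskin and Masur's count of saddle connections \cite{EM}.

\begin{lemma}\label{lem:count}
Let $\theta>1$ and $\abs I=\rho^2\ge1$. Let $\Xi$ be the set of $\eta\in I$ for which some $w\in\cW(y)$ satisfies $\norm{u_\eta w}\le M$ and $M/(2\rho)\le\abs{w_-}\le M/\rho$. Then $\abs\Xi\ll_{n,M,\theta}\rho\,\Theta(I)^\theta$.
\end{lemma}

\begin{proof}
Let $\eta_0$ be the left endpoint of $I$. Replace $y$ by $h_{1/\rho}u_{\eta_0}y$ and $\eta$ by $\xi=(\eta-\eta_0)/\rho^2$. This preserves the values of $\Theta$ on corresponding intervals. Now $I=[0,1]$, and each $\xi\in\Xi$ has a \emph{witness} $w\in\cW_M$ with
\begin{equation}\label{eq:witness}
M/2\le\abs{w_-}\le M,\qquad\abs{w_++\xi w_-}\le M/\rho.
\end{equation}
With $\Theta_0=\Theta([0,1])$, we must show that $\abs\Xi\ll\rho^{-1}\Theta_0^\theta$. Put $k=(\dim V)^2$.

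\subsubsection*{Claim} \emph{The distances between points of $\Xi$ that are at least $16/\rho$ lie in $k$ intervals, each with ratio of endpoints $\ll\Theta_0^{2\sigma k}$.}

\medskip
Let $w,w'$ be witnesses of $\xi,\xi'$. By \eqref{eq:witness}, the tensor $w_+\otimes w'_--w_-\otimes w'_+$ differs from $(\xi'-\xi)\,w_-\otimes w'_-$ by at most $2M^2/\rho$. So its norm is $\asymp\abs{\xi-\xi'}$ when $\abs{\xi-\xi'}\ge16/\rho$. This norm is the value at $w\otimes w'$ of a seminorm on $V\otimes V$. Witnesses have norm at most $3M$, and $\lambda_1(y)\ge1/(2\Theta_0)$ by the definition of $\Theta_0$. By (R), the tensors $w\otimes w'$ have integer coordinates $\ll\Theta_0^{2\sigma}$. Lemma~\ref{lem:windows} now proves the claim.

\medskip
For an interval $J\subset[0,1]$, put $e(J)=\abs J^{1/2}\Theta(J)$. By \eqref{eq:p} and \eqref{eq:witness},
\begin{equation}\label{eq:e}
e(J')\le2e(J)\ \text{ if }J'\subset J,\qquad e(J)\ge\tfrac1{2M}\ \text{ if }J\cap\Xi\ne\emptyset\text{ and }\abs J\ge1/\rho.
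\end{equation}
Choose $\theta_1\in(1,2)$ and $\epsilon>0$ with $\theta_1+6\epsilon\sigma k^2\le\theta$. Let $N$ be a large power of $2$, depending only on $n,M,\theta_1,\epsilon$. Let $j_*$ be the largest integer with $N^{-j_*}\ge16/\rho$. If $j_*<1$, then $\rho\ll1$ and there is nothing to prove. For $1\le j\le j_*$, let $\Sigma_j$ be the infimum of $\sum e(J)^{\theta_1}$ over finite covers of $\Xi$ by intervals $J\subset[0,1]$ of length $N^{-j}$. By \eqref{eq:e}, $\Sigma_1\ll\Theta_0^{\theta_1}$.

Suppose that $J$ has length $N^{-j}$ and meets $\Xi$. Divide it into $N$ equal parts $J'$. By Lemma~\ref{lem:height} and \eqref{eq:e}, with constants independent of $N$,
\[
\sum_{J'}e(J')^{\theta_1}\ll N^\epsilon e(J)^{\theta_1}+N^{1-(j+1)\theta_1/2}\ll N^\epsilon e(J)^{\theta_1}.
\]
So for large $N$ we have $N^\epsilon\ge4$ and $\Sigma_{j+1}\le N^{2\epsilon}\Sigma_j$.

Call $j\in[1,j_*)$ \emph{active} if some distance between points of $\Xi$ lies in $(N^{-j-1},N^{-j}]$. By the claim, the number $b$ of active indices is at most $2\sigma k^2\log\Theta_0/\log N+O(1)$. If none of $j,\ldots,j'-1$ is active, then for each $J$ of length $N^{-j}$ the set $J\cap\Xi$ lies in one subinterval of $J$ of length $N^{-j'}$. Hence $\Sigma_{j'}\le4\Sigma_j$ by \eqref{eq:e}. There are at most $b+1$ maximal runs of inactive indices, so
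\[
\Sigma_{j_*}\le4N^{3\epsilon b}\Sigma_1\ll\Theta_0^\theta.
\]
Finally, $\abs\Xi\le(2M)^{\theta_1}N^{-j_*}\Sigma_{j_*}$ by \eqref{eq:e}, and $N^{-j_*}\ll1/\rho$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:basic}]
We may assume that $L$ is large and $R\ge2$. For $w\in\cW_M$, the hypothesis gives $L^\delta\le M+3p_{[0,L]}(w)$. So $\Theta([0,L])\ll L^{1/2-\delta}$. Take $\theta=1+\delta/4$ and $\epsilon=\delta/4$. For $\rho=2^{-i}L^{1/2}\ge1$ with $i\ge0$, divide $[0,L]$ into $N=4^i$ intervals $I$ of length $\rho^2$. By Lemma~\ref{lem:height},
\begin{equation}\label{eq:mean}
\frac1N\sum_I\Theta(I)^\theta\ll1+N^{\theta/2+\epsilon-1}L^{\theta/2-\delta}=1+L^{-\delta/2}\rho^{1-3\delta/4}.
\end{equation}

We must bound the measure of the set of $\eta$ for which some $w\in\cW(y)$ has $\norm{u_\eta w}\le M$ and $\abs{w_-}\le M/R$. By Lemma~\ref{lem:count} and \eqref{eq:mean}, the $w$ with $M/(2\rho)\le\abs{w_-}\le M/\rho$ contribute
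\[
\ll L\bigl(\rho^{-1}+L^{-\delta/2}\rho^{-3\delta/4}\bigr).
\]
Only $\rho\ge R/2$ can occur, and the sum over these $\rho$ is $\ll L/R$.

The remaining $w$ have $\abs{w_-}\le ML^{-1/2}$. Choose $\rho\asymp L^{1/4}$. If $I$ contains a corresponding $\eta$, then $p_I(w)\ll1$, so $\Theta(I)\gg\rho$. By \eqref{eq:mean}, the proportion of such $I$ is $\ll L^{-1/4}+L^{-\delta/2}\ll1/R$.
\end{proof}

\section{Limiting distribution of unipotent segments}\label{sec:segments}

\begin{proposition}\label{prop:segments}
If $y_i\in\cL$, $z_i\in\R^n$ and $m(y_i,z_i)\to\infty$, then for all $f\in C_c(\cL)$,
\[
\int_0^1f(u(\eta z_i)y_i)\,d\eta\to\int f\,d\mu.
\]
\end{proposition}

We begin with a single orbit. The intermediate groups met here were studied in detail, for analytic submanifolds, in \cite{SY3}.

\begin{lemma}\label{lem:Ratner}
If no $w\in\cW(y)$ is fixed by $\{u_\eta\}$, then $\frac1L\int_0^Lf(u_\eta y)\,d\eta\to\int f\,d\mu$ as $L\to\infty$, for all $f\in C_c(\cL)$.
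\end{lemma}

\begin{proof}
Write $y=g\Z^{n+1}$. Let $\mathbf H$ be the smallest algebraic $\Q$-subgroup of $\SL_{n+1}$ containing $\{g^{-1}u_\eta g\}$. By Ratner's theorem \cite{Ratner} and \cite[Proposition~3.2]{Shah91}, the orbit equidistributes in $g\mathbf H(\R)^0\Z^{n+1}$. So we must show that $\mathbf H=\SL_{n+1}$.

The group $\mathbf H(\CC)$ is generated by the $\mathrm{Aut}(\CC)$-conjugates of $\{g^{-1}u_\eta g:\eta\in\CC\}$. Hence it is connected and has no nontrivial characters. Its fixed space in $\bigwedge^k\CC^{n+1}$, $1\le k\le n$, is defined over $\Q$, and so is zero by hypothesis. Thus $\mathbf H$ is irreducible on $\CC^{n+1}$, and hence semisimple. A connected semisimple irreducible linear group containing a transvection is the special linear group or a symplectic group \cite[Theorem~1.4]{Katz}. A symplectic group other than $\SL_2$ is excluded, since it fixes a nonzero vector of $\bigwedge^2\CC^{n+1}$.
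\end{proof}

The following covering lemma takes the place of the linearization theorem of Dani and Margulis \cite{DM}, and rests on the same idea.

\begin{lemma}\label{lem:cover}
Let $Y\subset\R^d$ be a ball. Let $Z$, $E_w$ and $Y_w$ be measurable subsets of $Y$, with $w$ in a countable set. Suppose that each point of $Y\setminus Z$ lies in at most $k$ of the $Y_w$. Suppose also that each point of $E_w$ is the center of a ball $B\subset Y_w$ with $\abs{E_w\cap5B}\le\omega\abs B$. Then $\abs{\bigcup_wE_w}\ll_d\abs Z+\omega k\abs Y$.
\end{lemma}

\begin{proof}
Let $Z^*$ be the set of centers of balls $B$ with $\abs{B\cap Z}>\abs B/2$. By the maximal inequality, $\abs{Z^*}\ll\abs Z$. By Vitali's lemma, among the given balls centered in $E_w\setminus Z^*$ there are disjoint ones $B_j$ such that the $5B_j$ cover $E_w\setminus Z^*$. Then $\abs{E_w\setminus Z^*}\le\omega\sum\abs{B_j}\le2\omega\abs{Y_w\setminus Z}$. Now sum over $w$.
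\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:segments}]
Put $m_i=m(y_i,z_i)$ and $L_i=\abs{z_i}$. By Minkowski's theorem, $L_i\to\infty$. Since $\mathrm O(n)$ is compact, we may assume that $z_i=L_ie_1$. We may also assume that the averages converge to a measure $\nu$, which is then invariant under $\{u_\eta\}$.

For $w\in\cW(y_i)$ we have $\max_{[0,L_i]}\norm{u_\eta w}\ge m_i/2$. Fix $K\ge1$ and $\eps\in(0,1)$, and let $Y=[-L_i,2L_i]$. By Theorem~\ref{thm:KM}, for large $i$ the set
\[
Z=\{\eta\in Y:\lambda_1(h_{1/K}u_\eta y_i)<\eps\}
\]
has measure $\ll_n\eps L_i$. The case $K=1$ shows that $\nu$ is a probability measure.

Fix $M\ge1$. For $w\in\cW(y_i)$ with $\abs{w_-}<M/K$, put
\[
E_w=\{\eta\in[0,L_i]:\norm{u_\eta w}<M\},\qquad Y_w=\{\eta\in Y:\norm{h_{1/K}u_\eta w}\le4M\}.
\]
Let $\eta\in E_w$. Then $m_i\le M+L_i\abs{w_-}$. So for large $i$ the interval $B$ with center $\eta$ and radius $KM/\abs{w_-}$ lies in $Y$, and hence in $Y_w$. Also $\abs{E_w}\le2M/\abs{w_-}=\abs B/K$. By Lemma~\ref{lem:cover} and (R), the open set $\{y:m(y,Ke_1)<M\}$ has $\nu$-measure $\ll_n\eps+(M/\eps)^\sigma/K$.

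Let $K\to\infty$, then $\eps\to0$, then $M\to\infty$. We find that $\nu$-almost every $y$ satisfies the hypothesis of Lemma~\ref{lem:Ratner}. Invariance and dominated convergence give $\nu=\mu$.
\end{proof}

\section{Stretching translates of balls in a nondegenerate submanifold}\label{sec:manifold}

\subsubsection*{Notation}
For $a=a(\bt)$ we have $au(z)a^{-1}=u(Az)$, where $A$ is diagonal. Put $T=\norm A$ and $\zeta=A\psi$. For $x\in\cL$ and $w\in\cW(x)$, put
\[
y(s)=au(\psi(s))x,\qquad F_w(s)=au(\psi(s))w.
\]
Then, for any partial derivative $\partial$ of order between $1$ and $l$,
\begin{equation}\label{eq:F}
F_w(s')=u(\zeta(s')-\zeta(s))F_w(s),\qquad\partial F_w(s)=X_{\partial\zeta(s)}F_w(s).
\end{equation}

Fix $s_0\in\Omega$ and $c_0>0$. Call $a$ \emph{adapted} if $\norm{D\zeta(s_0)}\ge c_0T$. Call $s_0$ \emph{regular} if the gradient of every coordinate $\psi_i$ is nonzero at $s_0$. We take $c_0$ so small that every $a(t)$ is adapted and, if $s_0$ is regular, every $a(\bt)$ is adapted.

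\begin{lemma}\label{lem:good}
If $U$ is a small enough ball centered at $s_0$, then there are $C_0>0$ and $\alpha\in(0,1]$ such that every $F=v_0+\sum_i\psi_iv_i$ with $v_i\in V$ has the following properties.
\begin{enumerate}
\item $\norm F$ is $(C_0,\alpha)$-good on $U$.
\item If $B(s,r)\subset U$, then $\sup_{B(s,r)}\norm F\asymp\max_{0\le j\le l}r^j\norm{D^jF(s)}\gg r^l\max_i\norm{v_i}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is \cite[Proposition~3.4]{KM}, applied to each coordinate. The last inequality in (2) follows from nondegeneracy. The first comparison in (2) holds for the Taylor polynomial of $F$ of degree $l$ at $s$, with constants depending only on $d,l,n$. The remainder is at most $\omega r^l\max_i\norm{v_i}$, where $\omega\to0$ as $U$ shrinks. So the comparison holds for $F$.
\end{proof}

Fix such a $U$, of radius at most $1$ and with closure in $\Omega$, on which $\norm{D\psi-D\psi(s_0)}\le c_0/4$. Let $B_0$ be the concentric ball that is $3^{n+5}$ times smaller. From now on implied constants may depend on $\psi$, $s_0$, $c_0$ and $U$.

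If $0\in J$, the $e_J$-coordinate of $u(\psi)w$ is $w_J+\sum_{i\notin J}\pm\psi_iw_{(J\setminus\{0\})\cup\{i\}}$, and $a$ multiplies it by $\prod_{i\notin J}t_i$. Every coordinate of $w$ occurs as one of these coefficients. So for a ball $B\subset U$ of radius $r$, Lemma~\ref{lem:good}(2) gives
\begin{equation}\label{eq:expand}
\tau(a(\bt),x,B)\gg_xr^l\min_it_i\qquad\text{if all }t_i\ge1.
\end{equation}

\begin{proposition}\label{prop:manifold}
There is $\gamma\in(0,1/4)$ with the following property. Let $a$ be adapted, $x\in\cL$, $B\subset B_0$ a ball, $M\ge1$, and $1\le R\le\tau(a,x,B)^\gamma$. Then there is a unit vector $v\in\R^d$ such that
\[
\cE=\{s\in B:m(y(s),RT^{-1}\partial_v\zeta(s))\le M\}
\]
has measure $\ll_M\abs B/R$. The implied constant is independent of $a$, $x$, $B$ and $R$.
\end{proposition}

To apply the basic estimate along tangent lines, we must show that it is rare for some $F_w$ to be small and almost stationary. We do this by expanding the tangent directions, a device also used in \cite{BY}. The expansion will be so mild that one matrix serves on a comparatively large ball. Consequently, goodness is needed only for linear combinations of $1,\psi_1,\ldots,\psi_n$. This is why $l$ derivatives suffice.

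\begin{lemma}\label{lem:twist}
Let $Q\ge1$, and let $P\subset\R^n$ be a subspace of dimension $d'\ge1$. Let $g_P\in G$ act by $Q^{-d'}$ on $e_0$, by $Q$ on $P$, and trivially on $P^\perp\subset\R^n$. For $w\in V$, $z\in\R^n$ and any unit vector $\xi_1\in P$,
\[
\norm{g_Pu(z)w}\ll_n\norm w+Q^{d'}\max_{\xi\in P,\ \abs\xi=1}\norm{X_\xi w}+Q^{-1}\norm{X_zw}+\dist(z,P)\norm{X_{\xi_1}w}.
\]
\end{lemma}

\begin{proof}
After a rotation, $P$ is spanned by $e_1,\ldots,e_{d'}$ and $\xi_1=e_1$. If $0\notin J$ and $j\in J$, then $\abs{w_J}\le\norm{X_{e_j}w}$. The vector $e_J$ is expanded by $g_P$ only if $0\notin J$ and $J$ meets $\{1,\ldots,d'\}$, and then by at most $Q^{d'}$. So the first two terms bound $\norm{g_Pw}$.

The vector $X_zw$ involves only the $e_J$ with $0\in J$. Such an $e_J$ is contracted by a factor of at least $Q$, unless $J\supset\{0,\ldots,d'\}$. In that case $e_J$ is fixed, and its coefficient in $X_zw$ is $\sum_{i\notin J}\pm z_iw_{(J\setminus\{0\})\cup\{i\}}$. Here $i>d'$, and each index set contains $1$ but not $0$. So the last term bounds this coefficient.
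\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:manifold}]
Let $\tau=\tau(a,x,B)$, and let $r$ be the radius of $B$. We may assume that $\tau$ and $R$ are large. Minkowski's theorem and \eqref{eq:F} give $\tau\ll1+Tr$. For $s\in B$ we have $B\subset B(s,2r)$. So, using Lemma~\ref{lem:good}(2),
\begin{equation}\label{eq:tau}
T\ge Tr\gg\tau,\qquad\max_{0\le j\le l}r^j\norm{D^jF_w(s)}\gg\tau\quad(s\in B,\ w\in\cW(x)).
\end{equation}
Put
\[
\beta=\frac1{12dl(l+3)},\quad\kappa=\frac{\alpha\beta}{2\sigma+\alpha},\quad\gamma=\frac{\alpha\kappa}7,\qquad K=\tau^\beta,\quad Q=K^l,\quad H=\tau^\kappa.
\]

\subsubsection*{Claim 1} \emph{The set of $s\in B$ for which some $w\in\cW(x)$ satisfies
\begin{equation}\label{eq:flat}
\norm{F_w(s)}\le H,\qquad\norm{DF_w(s)}\le HT\tau^{-1/6}
\end{equation}
has measure $\ll H^{-\alpha}\abs B$.}

\medskip
Let $r_1=rK^{-l-2}$. It suffices to bound the part of this set in a ball $B_1=B(s_1,r_1)$, $s_1\in B$, by $O(H^{-\alpha}\abs{B_1})$. Let $E_w$ be the set of $s\in B\cap B_1$ that satisfy \eqref{eq:flat}.

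Let $\Pi\subset\R^d$ be the span of the right singular vectors of $D\zeta(s_1)$ whose singular values are at least $T/K$. It contains a unit vector $v_1$ with $\abs{D\zeta(s_1)v_1}\gg T$, because $a$ is adapted. On $2B_1$ the derivative $D\zeta$ varies by $O(TK^{-l-2})$. Hence for $s\in2B_1$,
\begin{equation}\label{eq:sing}
\abs{D\zeta(s)v}\ge\frac{T\abs v}{2K}\ \ (v\in\Pi),\qquad\abs{D\zeta(s)v}\le\frac{2T\abs v}K\ \ (v\perp\Pi).
\end{equation}
Moreover, the subspace $P(s)=D\zeta(s)\Pi$ makes an angle $O(K^{-l-1})$ with $P(s_1)$. So $g=g_{P(s_1)}$ satisfies $\norm{gg_{P(s)}^{-1}}\ll1$.

Let $s\in E_w$, and define $\rho$ by $\max_{1\le j\le l}\rho^j\norm{D^jF_w(s)}=H$. By \eqref{eq:tau}, $\rho$ exists and $\rho\ll r(H/\tau)^{1/l}$. Hence $5K\rho\le r_1$. By \eqref{eq:F}, $\norm{D^jF_w(s)}\ll TH$. With \eqref{eq:flat} this gives
\[
\rho T\gg\min(\tau^{1/6},T^{1/2})\gg\tau^{1/6}.
\]

Let $s'\in B(s,K\rho)$, $z=\zeta(s')-\zeta(s)$ and $w'=F_w(s)$. Let $\xi_1$ be the unit vector along $D\zeta(s)v_1$, and let $\xi\in P(s)$ be any unit vector. Since $\norm{DF_w(s)}\le H/\rho$, we obtain from \eqref{eq:F}, \eqref{eq:sing} and Lemma~\ref{lem:good}(2) that
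\begin{gather*}
\norm{X_\xi w'}\ll\frac{KH}{\rho T},\qquad\norm{X_{\xi_1}w'}\ll\frac H{\rho T},\qquad\norm{X_zw'}\ll K^lH,\\
\dist(z,P(s))\ll K\rho\,(T/K+Tr_1)\ll\rho T.
\end{gather*}
As $Q^dK\le\tau^{1/6}$, Lemma~\ref{lem:twist} gives $\norm{g_{P(s)}F_w(s')}\ll H$. So, for a suitable constant $C_2$,
\[
B(s,K\rho)\subset Y_w:=\{s'\in2B_1:\norm{gF_w(s')}\le C_2H\}.
\]
On the other hand, $\sup_{B(s,5K\rho)}\norm{F_w}\gg KH$ by Lemma~\ref{lem:good}(2). By goodness,
\[
\abs{E_w\cap B(s,5K\rho)}\ll K^{-\alpha}\abs{B(s,K\rho)}.
\]

Let $Z=\{s\in2B_1:\lambda_1(gy(s))<1/H\}$. By \eqref{eq:tau} and Lemma~\ref{lem:good}(2), every $w\in\cW(x)$ has
\[
\sup_{2B_1}\norm{gF_w}\gg Q^{-d}K^{-l(l+2)}\tau\ge\tau^{1/2}.
\]
So $\abs Z\ll H^{-\alpha}\abs{B_1}$ by Theorem~\ref{thm:KM}. By (R), a point outside $Z$ lies in $\ll H^{2\sigma}$ of the sets $Y_w$. Since $H^{2\sigma}K^{-\alpha}=H^{-\alpha}$, Lemma~\ref{lem:cover} proves Claim~1.

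\subsubsection*{Claim 2} \emph{Let $L=\tau^{1/3}$. There are a unit vector $v$ with $\abs{\partial_v\zeta}\asymp T$ on $U$, and a set $B'\subset B$ with $\abs{B\setminus B'}\ll H^{-\alpha}\abs B$, such that $m(y(s),LT^{-1}\partial_v\zeta(s))>H$ for $s\in B'$.}

\medskip
Discard the set in Claim~1 and the set where $\lambda_1(y(s))<1/H$. The latter also has measure $\ll H^{-\alpha}\abs B$, by Theorem~\ref{thm:KM}. For each remaining $s$ there are $\ll H^{2\sigma}$ vectors $w$ with $\norm{F_w(s)}\le H$, and each has $\norm{DF_w(s)}>HT\tau^{-1/6}$. So the proportion of unit vectors $v$ such that $\norm{\partial_vF_w(s)}\le HT/L$ for one of these $w$ is $\ll H^{2\sigma}\tau^{-1/6}\le H^{-\alpha}$. A proportion $\gg1$ of the unit vectors satisfy $\abs{\partial_v\zeta(s_0)}\ge c_0T/2$, and for them $\abs{\partial_v\zeta}\ge c_0T/4$ on $U$. Claim~2 follows by Fubini's theorem and \eqref{eq:F}.

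\medskip
Let $s\in B'$ and $z=T^{-1}\partial_v\zeta(s)$, so that $\abs z\asymp1$. For $0\le\eta\le L$, put $s_\eta=s+\eta v/T$. Since $\psi$ is $C^2$,
\[
y(s_\eta)=u(O(L^2/T))\,u(\eta z)y(s),\qquad RT^{-1}\partial_v\zeta(s_\eta)=Rz+O(RL/T).
\]
Both errors have length at most $1$, by \eqref{eq:tau}. Thus $s_\eta\in\cE$ implies $m(u(\eta z)y(s),Rz)\le2M$. By Claim~2 we may apply Proposition~\ref{prop:basic} with $\delta=\kappa$ and with $z/\abs z$, $L\abs z$, $R\abs z$ in place of $z$, $L$, $R$. It gives $\abs{\{\eta\in[0,L]:s_\eta\in\cE\}}\ll L/R$. Integrating over $s$,
\[
\frac1L\int_0^L\abs{\{s\in B:s_\eta\in\cE\}}\,d\eta\ll(R^{-1}+H^{-\alpha})\abs B\ll\abs B/R.
\]
The integrand is at least $\abs\cE-O(\abs BL/(Tr))$, and $L/(Tr)\ll\tau^{-2/3}\le1/R$.
\end{proof}

\begin{corollary}\label{cor:average}
Let $f\in C_c(\cL)$ and $\epsilon>0$, and let $a,x,B,R$ be as in Proposition~\ref{prop:manifold}. There is a set $\cE\subset B$ of measure $\ll_{f,\epsilon}\abs B/R$ such that for every Borel set $C\subset B$ of positive measure,
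\begin{equation}\label{eq:average}
\Bigl|\frac1{\abs C}\int_Cf(y(s))\,ds-\int f\,d\mu\Bigr|\le\epsilon+\frac{2\norm f_\infty}{\abs C}\Bigl(\abs{C\cap\cE}+\sup_{\abs h\le R/T}\abs{C\triangle(C+h)}\Bigr).
\end{equation}
\end{corollary}

\begin{proof}
If $\tau=\tau(a,x,B)$ is bounded in terms of $f$ and $\epsilon$, take $\cE=B$. Otherwise use Proposition~\ref{prop:segments} to choose $M$ such that $\int_0^1f(u(\eta z)y)\,d\eta$ is within $\epsilon/2$ of $\int f\,d\mu$ whenever $m(y,z)>M$. Take $v$ and $\cE$ from Proposition~\ref{prop:manifold}. The function $f$ is uniformly continuous, and $R^2/T\ll\tau^{-1/2}$. So Taylor's formula gives
\[
\Bigl|\int_0^1f(y(s+\eta Rv/T))\,d\eta-\int f\,d\mu\Bigr|\le\epsilon\qquad(s\in B\setminus\cE).
\]
Averaging over $s\in C$ gives \eqref{eq:average}.
\end{proof}

\section{Equidistribution of translates of shrinking balls}\label{sec:equi}

Let $P_j(s)$ be the span of the partial derivatives of $\psi$ at $s$ of orders $1,\ldots,j$. The first case of the next lemma is also in \cite[\S5]{SY}.

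\begin{lemma}\label{lem:null}
Each of the following sets lies in a finite union of $C^1$ submanifolds of $\Omega$ of dimension $d-1$: the zero set of a nontrivial linear combination of $1,\psi_1,\ldots,\psi_n$; the set of points that are not regular; the set of $s$ with $\dim P_j(s)<\min(j,n)$ for some $j\le l$.
\end{lemma}

\begin{proof}
By the implicit function theorem, it suffices to find finitely many $C^1$ functions such that, at each point of the set, one of them vanishes and has nonzero gradient. In the first two cases, nondegeneracy shows that we may take the derivatives of orders $0,\ldots,l-1$ of the linear combination, or of the $\psi_i$.

In the third case, $P_i(s)=P_{i+1}(s)\ne P_{i+2}(s)$ for some $1\le i\le l-2$. Choose partial derivatives $\xi_1,\ldots,\xi_k$ of $\psi$, of orders at most $i$, that form a basis of $P_i(s)$ at $s$. Choose a partial derivative $\xi$ of order $i+1$ and an index $p$ with $\partial_p\xi(s)\notin P_i(s)$. Then $\xi_1\wedge\cdots\wedge\xi_k\wedge\xi$ vanishes at $s$. Its $\partial_p$-derivative there is $(\xi_1\wedge\cdots\wedge\xi_k\wedge\partial_p\xi)(s)\ne0$. We take the coordinates of the finitely many such products.
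\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let $s_i\to s_0$ and $r_i$ be the centers and radii of the $B_i$. Put $T_i=t_i^{n+1}$ and $\tau_i=\tau(a(t_i),x_i,B_i)$. Suppose that $\tau_i\to\infty$. Apply Corollary~\ref{cor:average} on $B_i$ with $R_i=\tau_i^\gamma$. By \eqref{eq:tau}, $R_i/(T_ir_i)\to0$. So \eqref{eq:average} gives equidistribution for $B_i$, and in fact for $s_i+r_iC$, where $C$ is any Borel subset of the unit ball of positive measure.

Conversely, suppose that $\sup_{B_i}\norm{F_{w_i}}\ll1$ along a subsequence, with $w_i\in\cW(x_i)$. If $T_ir_i$ is bounded along a further subsequence, then any limit measure along it is zero or is carried by one orbit of $u(\R^n)$. So assume that $T_ir_i\to\infty$. By Lemma~\ref{lem:good}(2), $\norm{F_{w_i}}\ll1$ on $2B_i$, and hence $r_i\norm{DF_{w_i}}\ll1$ on $B_i$. Let $z=\partial_1\psi(s_0)\ne0$. By \eqref{eq:F}, $X_zF_{w_i}\to0$ uniformly on $B_i$. Thus any limit measure is carried by
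\[
\{y\in\cL:X_zw=0\text{ for some }w\in\cW(y)\}.
\]
Since each $\bigwedge^k\R^{n+1}$ is irreducible, this set is the image of countably many proper subvarieties of $G$, and is $\mu$-null. In neither case is the limit $\mu$.

For the last assertion, suppose that $\dim P_j(s)\ge\min(j,n)$ for all $j\le l$. For $w\in\cW(x)$ of degree $k$, write $u(\psi(s))w=e_0\wedge w'+w''$, where $w'$ and $w''$ do not involve $e_0$. Let $j=\min(l,n+1-k)$. Then $\dim P_j(s)^\perp<k$, so no nonzero element of $\bigwedge^k\R^n$ is killed by $\iota_z$ for all $z\in P_j(s)$. By Lemma~\ref{lem:good}(2), for fixed $c>0$ and large $t$,
\[
\sup_{B(s,c/t)}\norm{F_w}\gg_{s,c}t^{n+1-k}\bigl(\norm{w'}+t^{-j}\norm{w''}\bigr)\ge t\norm{w'}+\norm{w''}.
\]
A bounded set contains only finitely many elements of $\cW(x)$. Hence $\tau(a(t),x,B(s,c/t))\to\infty$, unless $w'=0$ for some $w\in\cW(x)$. For each $w$, the condition $w'=0$ makes a fixed nontrivial linear combination of $1,\psi_1,\ldots,\psi_n$ vanish at $s$. Lemma~\ref{lem:null} and the first paragraph complete the proof.
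\end{proof}

\begin{proposition}\label{prop:ae}
Let $x\in\cL$ and $c>1$. Let $a_k=a(\bt_k)$, where all coordinates of $\bt_k$ are at least $c^k$, and let $T_k$ be the corresponding value of $T$. Let $R_k>0$ satisfy $\sum1/R_k<\infty$. Then almost every $s\in\Omega$ has the following property. Let $k_i\to\infty$ and $R_{k_i}/T_{k_i}\le r_i\to0$, let $h_i\in\R^d$ be bounded, and let $C$ be a bounded Borel set of positive measure. Then for $C_i=s+r_i(h_i+C)$ and all $f\in C_c(\cL)$,
\[
\frac1{\abs{C_i}}\int_{C_i}f(a_{k_i}u(\psi(s'))x)\,ds'\to\int f\,d\mu.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:null} we may work in the open ball $B_0$ around a regular point. By separability we may fix $f$ and $\epsilon>0$. Choose $R'_k\in[1,k^2]$ and $\delta_k\to0$ such that $R'_k/R_k\to0$ and $\sum1/(\delta_kR'_k)<\infty$. By \eqref{eq:expand}, Corollary~\ref{cor:average} applies to $a_k$, $B_0$ and $R'_k$ for large $k$. Let $\cE_k$ be the resulting set.

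By the maximal inequality, the centers of the balls in which $\cE_k$ has density greater than $\delta_k$ form a set of measure $\ll1/(\delta_kR'_k)$. Almost every $s$ lies in only finitely many of these sets. For such $s$ we have $\abs{C_i\cap\cE_{k_i}}/\abs{C_i}\to0$. The last term of \eqref{eq:average} also tends to $0$, because $R'_{k_i}/(T_{k_i}r_i)\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
By monotonicity, the integral converges if and only if $\sum1/R(2^k)$ converges. Let $s$ satisfy Proposition~\ref{prop:ae} for $a_k=a(2^k)$ and $R_k=2^{-n-1}R(2^k)$. Given $t_i\to\infty$, write $t_i=b_i2^{k_i}$ with $1\le b_i<2$, and pass to a subsequence along which $b_i\to b$. Then $r(t_i)\ge R_{k_i}/T_{k_i}$, and $f(a(b_i)\,\cdot)\to f(a(b)\,\cdot)$ uniformly. Since $\mu$ is invariant, \eqref{eq:local} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weights}]
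(1) By Lemma~\ref{lem:null} and approximation in $L^1$, we may take $\nu$ to be normalized Lebesgue measure on a ball $B\subset B_0$, with $s_0$ regular. By \eqref{eq:expand}, $\tau=\tau(a(\bt),x,B)\to\infty$. Apply Corollary~\ref{cor:average} with $C=B$ and $R=\tau^\gamma$. Here $R/T\to0$ by \eqref{eq:tau}.

(2) Rescale time so that $a_k$ has $T_k=2^k$. It suffices to treat one smooth $f\in C_c(\cL)$, for $s$ in one closed dyadic cube in $\Omega$. Put $\varphi_k(s)=\int_k^{k+1}f(a_tu(\psi(s))x)\,dt$. Let $\mathbb E_j$ denote averaging over dyadic cubes of side $2^{-j}$, and let $j_k=\lceil2\log_2k\rceil$. We ignore finitely many $k$.

The Lipschitz constant of $\varphi_k$ is $\ll2^k$, so $\varphi_k-\mathbb E_{k+j_k}\varphi_k\to0$ uniformly. Proposition~\ref{prop:ae}, with $R_k=k^2$ and the function $\int_0^1f(a_t\,\cdot)\,dt$, shows that $\mathbb E_{k-j_k}\varphi_k\to\int f\,d\mu$ almost everywhere. The functions $\xi_k=\mathbb E_{k+j_k}\varphi_k-\mathbb E_{k-j_k}\varphi_k$ are uniformly bounded, and $\xi_k\perp\xi_{k'}$ when $k'-j_{k'}\ge k+j_k$. So
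\[
\Bigl\|\frac1N\sum_{k\le N}\xi_k\Bigr\|_2^2\ll\frac{\log N}N.
\]
Hence these averages tend to $0$ almost everywhere along the squares. By boundedness they do so along all $N$, which proves (2).
\end{proof}

\section{Escape of mass under faster shrinking}\label{sec:escape}

We use the standard ubiquity argument of metric Diophantine approximation; compare \cite{BD}.

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
We work in a ball $B_0$ as in \S\ref{sec:manifold}. Fix $\eps\in(0,1)$, and put
\[
y_k(s)=a(2^k)u(\psi(s))x,\quad T_k=2^{(n+1)k},\quad R_k=R(2^k)/\eps,\quad r_k=R_k/T_k.
\]
We shall find $C_3$, independent of $\eps$, such that almost every $s\in B_0$ satisfies
\begin{equation}\label{eq:cusp}
\lambda_1(y_k(s')^*)\le C_3\eps\quad\text{for all }s'\in B(s,r_k)
\end{equation}
for infinitely many $k$. Taking $\eps=1/i$ then gives $t_i\to\infty$ such that the $a(t_i)$-translates of the balls $B(s,i\,r(t_i))$ leave every compact set, by Mahler's criterion. This proves the theorem.

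We use only the $k$ with $R_k\le k^2$. The sum of $1/R_k$ over these $k$ still diverges. Put
\[
Q_k=(R_k\eps^{d-n-1})^{1/d},\qquad\rho_k=C_4Q_kr_k/\eps,
\]
where $C_4\ge1$ is a large constant. Let $\mathcal R_k$ be the set of $s$ for which \eqref{eq:cusp} holds with $2r_k$ in place of $r_k$.

\subsubsection*{Claim} \emph{For large $k$, in every ball $B_1\subset B_0$ of radius $2^{-k/(2l)}$, the points within $\rho_k$ of $\mathcal R_k$ occupy at least half of the measure.}

\medskip
Let $s_1$ be the center of $B_1$, and let $P=D\psi(s_1)\R^d$. Let $g\in G$ act by $R_k/\eps$ on $e_0$, by $Q_k^{-1}$ on $P$, and by $1/\eps$ on $P^\perp\subset\R^n$. Then $\norm{g^{\pm1}}\le k^{O(1)}$ for large $k$, while $\tau(a(2^k),x,B_1)\gg2^{k/2}$ by \eqref{eq:expand}. By Theorem~\ref{thm:KM}, for half of the $s\in B_1$ the lattice $g^{-1}y_k(s)$ lies in a compact set independent of $k$ and $\eps$. So does its dual $gy_k(s)^*$. This dual therefore has a basis of bounded vectors, one of which has $e_0$-coordinate of size $\asymp1$. Thus $y_k(s)^*$ contains a vector $(q,p+p')$ with $p\in P$, $p'\in P^\perp$ and
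\[
\abs q\asymp\eps/R_k,\qquad\abs p\ll Q_k,\qquad\abs{p'}\ll\eps.
\]
For any $s'$, the lattice $y_k(s')^*$ contains
\begin{equation}\label{eq:dual}
\bigl(q,\ p+p'-T_kq(\psi(s')-\psi(s))\bigr).
\end{equation}
Solve $T_kq\,D\psi(s_1)h=p$ for $h\in\R^d$. Then $\abs h\le\rho_k$ if $C_4$ is large. For $s'\in B(s+h,2r_k)$ and large $k$,
\[
\psi(s')-\psi(s)=D\psi(s_1)h+O(r_k+\rho_k2^{-k/(2l)})=D\psi(s_1)h+O(r_k).
\]
Since $T_k\abs q\asymp\eps/r_k$, the vector \eqref{eq:dual} has length $\ll\eps$. So $s+h\in\mathcal R_k$ for a suitable $C_3$, which proves the claim.

\medskip
Fix a ball $B\subset B_0$. By the claim, for large $k$ a maximal $2\rho_k$-separated subset of $\mathcal R_k\cap\frac12B$ has $\asymp\abs B\rho_k^{-d}$ points. Let $E_k\subset B$ be the union of the balls of radius $r_k$ around them. Every $s\in E_k$ satisfies \eqref{eq:cusp}. We have $\abs{E_k}\asymp\omega_k\abs B$, where $\omega_k=(r_k/\rho_k)^d$ is a constant multiple of $1/R_k$. For $j<k$, separation gives
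\[
\abs{E_j\cap E_k}\ll\abs B\rho_j^{-d}\bigl(1+(r_j/\rho_k)^d\bigr)r_k^d=\abs B\,\omega_j\bigl((r_k/r_j)^d+\omega_k\bigr).
\]
If $R_k\le2^{k-j}R_j$, then $r_k/r_j\le2^{j-k}$. Otherwise $\abs{E_k}\ll2^{j-k}\omega_j\abs B$. In both cases,
\[
\abs{E_j\cap E_k}\ll\abs B\,\omega_j(2^{j-k}+\omega_k).
\]
Since $\sum\omega_k=\infty$, the second moment form of the Borel--Cantelli lemma gives
\[
\abs{\limsup E_k}\ge\limsup_{N\to\infty}\frac{\bigl(\sum_{k\le N}\abs{E_k}\bigr)^2}{\sum_{j,k\le N}\abs{E_j\cap E_k}}\gg\abs B,
\]
with a constant independent of $B$. By the Lebesgue density theorem, almost every $s\in B_0$ satisfies \eqref{eq:cusp} infinitely often.
\end{proof}

\end{document}
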